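\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\A{\mathbb A}
\def\G{\mathcal G}\def\cL{\mathcal L}\def\N{\mathcal N}\def\h{\mathfrak h}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\PGL{{\rm PGL}}\def\SU{{\rm SU}}\def\SO{{\rm SO}}
\def\Hom{{\rm Hom}}\def\Ind{{\rm Ind}}\def\Sym{{\rm Sym}}

\title[Jacquet--Langlands and rational cohomology]{The Jacquet--Langlands correspondence and the rational cohomology of ${\rm PGL}_2$ over a CM field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a quaternion algebra over a CM field with $r$ complex places. A cohomological cusp form on $PB^\times$ and its Jacquet--Langlands transfer both contribute to cohomology in the degrees from $r$ to $2r$. We match the two contributions by rational maps that commute with the exterior algebra action of Prasanna and Venkatesh. Hence the period matrices agree in every degree, including the intermediate ones. Trivial coefficients are allowed. There is a local condition at the ramified places of $B$, which always holds for Eichler orders.
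\end{abstract}

\maketitle

\begin{center}{\bf Introduction}\end{center}
\medskip

This article shows that, over a CM field, the Jacquet--Langlands correspondence respects the rational structure on cuspidal cohomology in all degrees simultaneously. In the lowest degree that structure can be measured against torus cycles, and Poincar\'e duality then gives the highest degree. For a general cusp form no such cycles are known in the degrees in between. We construct rational correspondences between the two spaces instead, from the lowest cohomology of a unitary group in four variables.

Let $F$ be a totally imaginary field with $r$ archimedean places, and let $B$ be a quaternion division algebra over $F$, ramified at a set $\Sigma$ of places. Let $Y$ and $Y_B$ be locally symmetric spaces for $\PGL_2$ and $PB^\times$. Fix a coefficient system defined over a number field $E$ on both, and write $H$ and $H_B$ for the cuspidal cohomology. A cohomological cuspidal representation $\pi$ of $\PGL_2(\A_F)$ that has a transfer $\pi^B$ cuts out summands $H(\pi)\subset H\otimes\C$ and $H_B(\pi)\subset H_B\otimes\C$. Both are free modules over an exterior algebra $\Lambda$ on $r$ generators. The action of $\Lambda$ is defined with harmonic forms, so it has no evident relation to either $E$-structure.

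When $F$ is a CM field with maximal totally real subfield $F^+$, call a place $v\in\Sigma$ \emph{exceptional} for $\pi$ if $\pi_v$ is supercuspidal and one of the following holds:
\begin{enumerate}
\item $v$ is ramified over $F^+$;
\item $v$ is split over $F^+$, its conjugate $\bar v$ is not in $\Sigma$, and $\pi_v\otimes\xi\simeq\pi_{\bar v}$ for every character $\xi$ with $\xi^2=1$.
\end{enumerate}
Our main result (Thm.\,\ref{thm:main}) is as follows.

\medskip
\noindent{\bf Theorem.} {\it Let $F$ be a CM field. In (i) and (ii), assume that no place is exceptional for $\pi$.
\begin{enumerate}
\item[(i)] Every graded $\Lambda$-linear map $H_B(\pi)\to H(\pi)$ is a complex linear combination of graded $\Lambda$-linear maps $H_B\to H$ defined over $E$.
\item[(ii)] If $E$ contains the Hecke eigenvalues of $\pi$, then an element of $\Lambda$ preserves the $E$-structure of $H_B(\pi)$ if and only if it preserves that of $H(\pi)$.
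\item[(iii)] Take trivial coefficients, and levels that agree away from $\Sigma$ and are given at $\Sigma$ by maximal orders and Iwahori subgroups respectively. There is a Hecke-equivariant, graded, $\Lambda$-linear isomorphism over $\Q$ from $H_B$ onto the $\Sigma$-new part of $H$. In each degree the quotient of the squared regulators of these two spaces is rational.
\end{enumerate}}
\medskip

To prove it, we choose a quadratic extension $K\subset B$ of $F$. This gives a homomorphism from $B^1\times\SL_2$ to a special unitary group $\G$ in four variables. A class of degree $3r$ for $\G$ restricts to a middle-degree class on $Y_B\times Y$, and so gives a map $H_B\to H$. In this degree only one family of nontrivial archimedean representations of $\G$ occurs. As a result \emph{every} such map is $\Lambda$-linear (Thm.\,\ref{thm:linear}), and it is never necessary to decide whether a particular class is rational. It remains to find one complex class that acts nontrivially on $\pi^B$. We take a theta lift of a Hecke character $\mu$ of $K$ (Thm.\,\ref{thm:theta}).

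Two auxiliary problems arise. The first is to find $K$ and $\mu$ such that $\mu$ is algebraic of large infinity type and $\pi^B$ has a nonzero $\mu$-period. This is solved in Sect.\,\ref{sec:nv}, using the Fourier expansion of a cusp form on $\SO_5$ over $F^+$. The second is to compute the effect of the archimedean Godement--Jacquet integral on cohomology. In Sect.\,\ref{sec:arch} we show that it acts by the same scalar in degrees one and two, and that for the theta class this scalar is not zero.

The closest earlier work is that of Ichino and Prasanna \cite{IP}. Over totally real fields they realize the Jacquet--Langlands correspondence by Hodge classes, and the idea of restricting a cohomological theta lift from a larger group is theirs. For fields with one complex place, Calegari and Venkatesh \cite[\S5.2]{CV} compare regulators by means of Waldspurger's formula \cite{Wa}. That method sees only the extreme degrees. Bartel and Page \cite{BP} compare regulators of Vign\'eras pairs, which come from a single quaternion algebra. For $r\ge2$ and a general $\pi$, we know of no earlier comparison of the full period matrices.

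Prasanna and Venkatesh \cite{PV} conjecture that the rational structure on $H(\pi)$ is governed by a motivic cohomology group that depends only on the adjoint motive of $\pi$. The periods should therefore be independent of the inner form. They state this in the lowest degree, and point to the lack of cycles as an obstacle to testing the conjecture in intermediate degrees \cite[\S1.4]{PV}. The theorem proves this independence in all degrees, without assuming anything about motives; see Sect.\,\ref{sec:PV}. It does not prove their conjecture itself.

The CM hypothesis and the condition on exceptional places are used only in Sect.\,\ref{sec:nv}. For other totally imaginary fields, or when there are exceptional places, we obtain the result only under the assumption that a suitable toric period is nonzero. Sect.\,\ref{sec:nv} is also the only place where the endoscopic classification for $\SO_5$ is used. A reader who grants Prop.\,\ref{prop:nv} can skip that section.

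\section{\bf Preliminaries}

\subsection{Fields and groups}
Let $F$, $r$, $B$ and $\Sigma$ be as above, and put $\A=\A_F$. Write $G=\PGL_2$ and $G_B=PB^\times$, and let $B^1$ be the group of elements of norm one. Put $\epsilon(B_v)=-1$ for $v\in\Sigma$ and $\epsilon(B_v)=1$ otherwise. At each archimedean place fix $F_v\simeq\C$ and $B_v\simeq M_2(\C)$. For an algebraic group $R$, the adelic points modulo the rational points are denoted $[R]$. On $\C$, the symbol $|\cdot|$ is the ordinary modulus.

\subsection{Spaces and coefficients}
Let $X=\SL_2(\C)/\SU(2)$ be hyperbolic space, with base point $o$ and distance $d$. For compact open subgroups $U$ and $U_B$ of the finite adelic groups, put
$$
Y=G(F)\backslash X^r\times G(\A_f)/U,\qquad Y_B=G_B(F)\backslash X^r\times G_B(\A_f)/U_B .
$$
These are oriented orbifolds of dimension $3r$, and $Y_B$ is compact.

For an even integer $j\ge0$ put $M_j=\Sym^j\C^2\otimes\overline{\Sym^j\C^2}$. Our coefficient system is $M=\bigotimes_{v|\infty}M_{j_v}$. Let $E\subset\C$ be a number field over which $M$ has models as a representation of ${\rm Res}_{F/\Q}G$ and of ${\rm Res}_{F/\Q}G_B$. If $M$ is trivial we may take $E=\Q$. Each model carries a nondegenerate invariant bilinear form.

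\section{\bf The cohomology of $\PGL_2$ and of a unitary group}

\subsection{The archimedean complex}
For $s\in\R$, let $\sigma_{j,s}$ be the representation of $\SL_2(\C)$ unitarily induced from ${\rm diag}(t,t^{-1})\mapsto(t/\bar t)^{j+1}|t|^{is}$. It is tempered and self-dual. Let
$$C^q(\sigma_{j,s})=\Hom_{\SU(2)}(\wedge^q\mathfrak p,\ \sigma_{j,s}\otimes M_j)$$
be the relative Lie algebra complex, where $\mathfrak p$ is the tangent space of $X$ at $o$.

\begin{lemma}\label{lem:complex}
The space $C^q(\sigma_{j,s})$ is a line for $q=1,2$ and is zero otherwise. The differential vanishes if and only if $s=0$.
\end{lemma}

\begin{proof}
We count $\SU(2)$-types, as is done for $s=0$ in \cite[\S4.1]{Ra}. The types of $\sigma_{j,s}$ have dimensions $2j+3,2j+5,\dots$, and each occurs once. The largest type of $M_j$ has dimension $2j+1$. The largest type of $\mathfrak p\otimes M_j$ has dimension $2j+3$ and occurs once. This gives the first assertion. The Casimir eigenvalues of $\sigma_{j,s}$ and $M_j$ agree only for $s=0$. The differential is zero when they agree, and the complex is acyclic when they do not \cite[II.3.1]{BW}.
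\end{proof}

Put $\pi_\infty=\bigotimes_v\sigma_{j_v,0}$ and $A=\bigotimes_vC^\bullet(\sigma_{j_v,0})$. Then $A$ is the relative Lie algebra cohomology of $\pi_\infty\otimes M$. Invariant bilinear forms on $\pi_\infty$ and $M$ give a perfect Poincar\'e pairing $(\ ,\ )$ on $A$. Choose an isomorphism $C^1\to C^2$ at each place. With the usual signs these operators generate an exterior algebra $\Lambda$, over which $A$ is free of rank one.

\subsection{Cuspidal cohomology}
Let $H\subset H^\bullet(Y,M_E)$ be the cuspidal cohomology. Let $H_B\subset H^\bullet(Y_B,M_E)$ be the Hecke complement of the classes coming from one-dimensional representations. Both are direct summands defined over $E$, and $H$ lifts uniquely and Hecke-equivariantly to cohomology with compact supports; see \cite{Bo,Ha87}. In particular, Poincar\'e duality gives perfect $E$-valued pairings on $H$ and on $H_B$. We have
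\begin{equation}\label{eqn:dec}
H\otimes\C=A\otimes\N,\qquad H_B\otimes\C=A\otimes\N_B ,
\end{equation}
where $\N$ and $\N_B$ are the spaces of homomorphisms from $\pi_\infty$ to cusp forms of the given level. By multiplicity one, $\N=\bigoplus\pi_f^U$ is a sum of pairwise non-isomorphic simple Hecke modules, and so is $\N_B$. Under \eqref{eqn:dec} the Poincar\'e pairing is the pairing on $A$ tensored with the bilinear Petersson pairing. The Hodge star operator acts through $A$.

A graded map $H_B\otimes\C\to H\otimes\C$ commutes with $\Lambda$ exactly when it has the form $1_A\otimes u$. We call such maps \emph{$\Lambda$-linear}. Hecke operators are $\Lambda$-linear, and so are transposes of $\Lambda$-linear maps.

\begin{lemma}\label{lem:hecke}
Suppose that, for some levels, there is an $E$-rational $\Lambda$-linear map whose component $H_B(\pi)\to H(\pi)$ is nonzero. Then, for all levels, each $\Lambda$-linear map $H_B(\pi)\to H(\pi)$, extended by zero, is in the complex span of the $E$-rational $\Lambda$-linear maps $H_B\to H$.
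\end{lemma}

\begin{proof}
These spans are stable under composition with complex Hecke operators on both sides, including those that change the level. Apply the density theorem to the simple, pairwise non-isomorphic summands of $\N_B$ and of $\N$.
\end{proof}

\subsection{The unitary group}\label{sec:unitary}
Let $K\subset B$ be a quadratic extension of $F$. The norm form on $B$ makes $W=B\otimes_FF^2$ a symplectic space. With $K$ acting by left multiplication, it underlies a split skew-hermitian space of dimension four over $K$. Put $\G=\SU(W)$. Right multiplication on $B$ and the standard action on $F^2$ give a homomorphism
$$
S:=B^1\times\SL_2\longrightarrow\G .
$$

An archimedean place $v$ splits in $K$. The eigenspaces of $K_v$ give a polarization $W_v=V\oplus V^*$, and $\G(F_v)=\SL(V)$. We identify $V$ with $M_2(\C)$, so that $(g,g')\in S(F_v)$ acts by $x\mapsto gxg'^{-1}$. We use the norm $|x|^2={\rm tr}(xx^*)$ on $V$.

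For a unitary character $\chi$ of $\C^\times$, let $I(\chi)$ be the space of $\SU(4)$-finite functions on $V\smallsetminus0$ satisfying
$$f(tx)=\chi(t)|t|^{-4}f(x).$$
It is unitarily induced from the stabilizer of a line.

\begin{prop}\label{prop:low}
Let $\Gamma\subset\G(F)$ be a congruence subgroup, and let $\cL=\bigotimes\cL_v$ be an irreducible finite-dimensional representation of $\G(F_\infty)$. Then $H^{3r}(\Gamma,\cL)$ is spanned by invariant forms and by classes $[\Theta\circ\bigotimes_v\eta_v]$ of the following kind:
\begin{itemize}
\item $\Theta$ maps a representation $\bigotimes_{v|\infty}I_v$ to automorphic forms;
\item each $I_v$ is some $I(\chi_v)$, or its analogue on $V^*$;
\item each $\eta_v$ is a relative Lie algebra $3$-cocycle for $I_v\otimes\cL_v$.
\end{itemize}
\end{prop}

\begin{proof}
We use the following theorem of Grobner \cite{Gr}, which rests on Franke's filtration \cite{Fr}. If $q<\frac12\dim_\R N(F_\infty)$ for the unipotent radical $N$ of every maximal $F$-parabolic subgroup, then $H^q(\Gamma,\cL)$ is represented by square-integrable automorphic forms. The maximal $F$-parabolic subgroups of $\G$ have types $(1,2,1)$ and $(2,2)$ over $\C$. So the theorem applies for $q<4r$.

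If a square-integrable representation is trivial at one archimedean place, then it is trivial, by strong approximation. It then contributes invariant forms. A nontrivial irreducible unitary representation of $\SL_4(\C)$ with cohomology is induced from a unitary character of a proper parabolic subgroup. Its cohomology begins in degree equal to the complex dimension of the unipotent radical \cite{En,VZ}. This dimension is at least $3$, with equality only for the types $(3,1)$ and $(1,3)$. The K\"unneth formula finishes the proof.
\end{proof}

Since $V^*\simeq V$ under $S(F_v)$, the two kinds of $I_v$ need not be distinguished after restriction to $S$.

\subsection{Correspondences}\label{sec:corr}
Let $\cL$ be a finite-dimensional representation of $\G(F_\infty)$, let $c\in H^{3r}(\Gamma,\cL)$, and let $p:\cL\to M\boxtimes M$ be $S(F_\infty)$-equivariant. Choose a product $\Gamma_S\subset S(F)$ of torsion-free congruence subgroups that maps into $\Gamma$ and into $U_B\times U$. Then $Y_S=\Gamma_S\backslash(X^r\times X^r)$ is a finite cover of a component of $Y_B\times Y$. Define a graded map $T_{c,p}:H_B\otimes\C\to H\otimes\C$ by
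\begin{equation}\label{eqn:T}
(T_{c,p}x,y)=\int_{Y_S}p(c)\cup x\cup y ,
\end{equation}
where $y$ is taken with compact supports. By \cite{Bo}, the integral can be computed with the rapidly decreasing harmonic representative of $y$ and any representative of $c$ of moderate growth.

If $\cL$, $c$ and $p$ are defined over $E$, then so is $T_{c,p}$. Every $\cL$ is a summand of a representation defined over $\Q$, and $T_{c,p}$ is bilinear in $(c,p)$. Therefore \emph{every $T_{c,p}$ is a complex linear combination of maps of the same kind that are defined over $E$.}

\section{\bf Toric periods and a non-vanishing result}\label{sec:nv}

\subsection{Statement}
Let $K\subset B$ be a quadratic extension of $F$, and let $\mu$ be a character of $\A_K^\times/K^\times\A^\times$. At an archimedean place identify $K_v^\times/F_v^\times$ with $\C^\times$ by $(z_1,z_2)\mapsto z_1/z_2$.

\begin{defn}
The pair $(K,\mu)$ is \emph{adapted} to $\pi^B$ if $\mu_v(z)=(z/\bar z)^{m_v}$, with integers $|m_v|\ge j_v+2$, at all archimedean $v$, and if $\int_{[K^\times/F^\times]}\varphi(t)\mu(t)\,dt\ne0$ for some $\varphi\in\pi^B$.
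\end{defn}

\begin{prop}\label{prop:nv}
If $F$ is a CM field and no place is exceptional for $\pi$, then $\pi^B$ has an adapted pair.
\end{prop}

We transfer $\pi$ to $\SO_5$ over $F^+$, in the spirit of Harris--Soudry--Taylor \cite{HST}. The use of Fourier expansions to produce nonzero periods and central values goes back to Li \cite{Li} and Jiang--Zhang \cite{JZ2}. Here we must also control the local signs and the infinity type.

\subsection{Results used}\label{sec:used}
Let $\Pi$ be a cuspidal representation of $\GL_4(\A_{F^+})$ whose exterior square $L$-function has a pole at $1$. Let $\Phi_w$ be its local parameters. A \emph{sign function} $\rho_w$ assigns $\pm1$ to each isomorphism class of irreducible symplectic constituents of $\Phi_w$. We extend it multiplicatively to symplectic subrepresentations, the other constituents contributing $1$. For finite $w$, sign functions index the members $\tau(\rho_w)$ of the $L$-packets on the two forms of $\SO_5$. The form is split exactly when $\rho_w(\Phi_w)=1$.

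Suppose that a quadratic space $V_5$ is the sum of a hyperbolic plane $\langle e,e'\rangle$ and a space $V_3$. The stabilizer of $e$ is $P_1=\SO(V_3)\ltimes N$, with $N\simeq V_3$. Fix an additive character $\psi$. An anisotropic vector $\lambda\in V_3$ defines the character $\psi((\cdot,\lambda))$ of $N$. Its stabilizer in $\SO(V_3)$ is $k^\times/F^{+\times}$ for a quadratic algebra $k$. Together with a character $\chi$ of this torus, $\lambda$ defines \emph{$(\lambda,\chi)$-Bessel} periods and local Bessel functionals.

\begin{enumerate}
\item[(a)] (Multiplicity formula \cite{Ar,Is}.) Let $\rho_w$ be sign functions at the finite places, almost all trivial, with $\prod\rho_w(\Phi_w)=1$. At each real place choose any member of the packet of $\Phi_w$ on $\SO(3,2)$. Then the resulting tensor product $\tau$ occurs in the discrete spectrum of the corresponding group $\SO(V_5)$. If $\tau_\infty$ is tempered, then $\tau$ is cuspidal \cite{Wl}.
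\item[(b)] (Local Gross--Prasad conjecture \cite{MW}.) If $w$ is finite and $\tau(\rho_w)$ has a nonzero $(\lambda,\chi_w)$-Bessel functional, then for each symplectic $\Phi'\subset\Phi_w$,
$$\rho_w(\Phi')=\varepsilon(\Phi'\otimes\Ind\chi_w)\,\eta_{k,w}(-1)^{\dim\Phi'/2}.$$
Here $\eta_k$ is the quadratic character of $k/F^+$.
\item[(c)] (\cite{JZ}; see also \cite[Thm.\,1.1]{FM}.) If $k$ is a field and a cuspidal $\tau$ as in (a) has a nonzero $(\lambda,\chi)$-Bessel period, then $L(\frac12,\Pi\times\Ind\chi)\ne0$.
\item[(d)] (\cite{Wa,Tu,Sa}.) Suppose that $L(\frac12,\pi\times\Ind\mu)\ne0$, and that
$$\varepsilon(\pi_v\times\Ind\mu_v)\,\eta_{K,v}(-1)=\epsilon(B_v)\quad\text{for all finite }v.$$
Then $K$ embeds in $B$, and the $\mu$-period is nonzero on $\pi^B$.
\end{enumerate}
The statements left unproved in \cite{Ar} are supplied by \cite{AGIKMS} and by the preprint \cite{HD}.

\subsection{The finite places}
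Let $\phi_v$ be the parameter of $\pi_v$. Let $\Phi_v$ be its induction to $F^+_w$, where $v|w$, and put $\Phi_w=\bigoplus_{v|w}\Phi_v$.

\begin{lemma}\label{lem:signs}
After twisting $\pi$ by a quadratic character, $\pi$ is not invariant under ${\rm Gal}(F/F^+)$, and there are sign functions, almost all trivial, with $\rho_w(\Phi_v)=\epsilon(B_v)$ for every finite $v$.
\end{lemma}

\begin{proof}
A quadratic character can be prescribed at finitely many places, so we may twist locally. To destroy Galois invariance, take a split pair of places at which $\pi$ is unramified, and twist by a ramified character at just one of them. If no place of $\Sigma$ lies over $w$, take $\rho_w$ trivial. Now let $v\in\Sigma$, so that $\phi_v$ is irreducible.

Suppose $v$ is split. If $\bar v\in\Sigma$, give both $\phi_v$ and $\phi_{\bar v}$ the sign $-1$. If not, then since $v$ is not exceptional we can twist so that $\phi_v\not\simeq\phi_{\bar v}$. Give only $\phi_v$ the sign $-1$.

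Suppose $v$ is not split. If $\Phi_v$ is irreducible, it is symplectic, and we give it the sign $-1$. Otherwise $\Phi_v=\phi_0\oplus\phi_0\eta$, where $\eta$ is the character of $F_v/F_w^+$. The two summands are non-isomorphic, and $\det\phi_0\in\{1,\eta\}$. If $\det\phi_0=1$, give them opposite signs. We can always reduce to these cases. If $\pi_v$ is special, twist it to the Steinberg representation, for which $\det\phi_0=1$. If $\pi_v$ is supercuspidal, then $\eta$ is unramified. When $\det\phi_0=\eta$, twist by an unramified square root of $\eta$, whose restriction to the Weil group of $F_v$ is quadratic.
\end{proof}

\subsection{The real places}
Let $w$ be real, and let $j=j_v$ for the place $v$ above it. Then $\Phi_w$ is twice the parameter of the discrete series $D$ of $\PGL_2(\R)$ of weight $j+2$. Its packet on $\SO(3,2)$ consists of the summands of $\Ind_Q D$, where $Q$ is the stabilizer of an isotropic plane. Call $\lambda\in V_3$ \emph{timelike} if its orthogonal complement in $V_3$ is definite. Its stabilizer is then $\C^\times/\R^\times$, with characters $\chi_m(z)=(z/\bar z)^m$.

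\begin{lemma}\label{lem:real}
Some member of this packet contains a smooth vector $y\ne0$ with the following properties.
\begin{enumerate}
\item Every continuous $(N,\psi((\cdot,\lambda)))$-equivariant functional with $\lambda$ not timelike kills $y$.
\item Every continuous $(\lambda,\chi_m)$-Bessel functional with $\lambda$ timelike and $|m|\le j+1$ kills $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\mapsto n(x)$ and $x\mapsto a(x)$ be equivariant identifications of $V_3$ with ${\rm Lie}\,N$ and $\mathfrak{so}(V_3)$. Thus $a(\lambda)$ generates the rotations about $\lambda$. For dual bases $(x_i)$ and $(x_i^*)$ of $V_3$, consider the Pauli--Lubanski element and the Laplacian
$$
\mathsf P=\sum n(x_i^*)a(x_i),\qquad \Delta=\sum n(x_i^*)n(x_i).
$$
A $(\lambda,\chi_m)$-Bessel functional is an eigenvector for both. Its eigenvalues are constant multiples of $\pm m|(\lambda,\lambda)|^{1/2}$ and of $(\lambda,\lambda)$. So it kills the image of $\mathsf P^2-c\,m^2\Delta$, for a constant $c$ independent of $\lambda$ and $m$. Let $f\neq 0$ be a Schwartz function on $N$ whose Fourier transform has compact support in the timelike cone. Then every vector in the image of the operator
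$$
\mathsf R=f*\prod_{m=0}^{j+1}(\mathsf P^2-c\,m^2\Delta)
$$
has properties (1) and (2). It suffices to show that $\mathsf R\ne0$ on the smooth vectors of $\Ind_QD$.

The group $P_1$ is transitive on the isotropic planes not orthogonal to $e$, and these form a set of full measure. Take the plane $\langle e',u\rangle$, with $u\in V_3$ isotropic. Its stabilizer in $P_1$ acts on it through the mirabolic group $e'\mapsto e'+tu$, $u\mapsto t'u$. The kernel is the stabilizer $U_u$ of $u$ in $\SO(V_3)$. By the Kirillov model, the restriction of $D$ to the mirabolic group is induced from $\psi(t)$. Hence, as unitary representations,
$$
(\Ind_QD)|_{P_1}\ \simeq\ \Ind_{U_u\times\R u}^{P_1}(1\otimes\psi)\ \simeq\ L^2(Z),
$$
where $Z=\{(u,\lambda)\in V_3\times V_3:(u,u)=0,\ (u,\lambda)=1\}$. The second isomorphism is the Fourier transform along $N$. Here $\SO(V_3)$ acts naturally, and $x\in N$ acts by multiplication by $\psi((x,\lambda))$.

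In this model $f$ and $\Delta$ multiply by functions of $\lambda$. The operator $\mathsf P$ is a nonzero multiple of the vector field that rotates $u$ about $\lambda$, and this field does not vanish for timelike $\lambda$. So $\mathsf R$ is a differential operator with nonzero leading term, and its adjoint is nonzero on $C_c^\infty(Z)$. Since the smooth vectors of $\Ind_QD$ are dense in $L^2(Z)$, the operator $\mathsf R$ cannot kill all of them.
\end{proof}

\subsection{Proof of Prop.\,\ref{prop:nv}}
Twisting $\pi$ by a quadratic character $\xi$ only replaces $\mu$ by $\mu\cdot(\xi\circ N_{K/F})$. So we may assume the conclusion of Lem.\,\ref{lem:signs}. Then the automorphic induction $\Pi$ of $\pi$ to $F^+$ is cuspidal \cite{AC}. Its partial exterior square $L$-function is the product of the partial zeta function of $F$ and a twisted Asai $L$-function, which does not vanish at $1$ \cite{Sh}. So Sect.\,\ref{sec:used} applies to $\Pi$.

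We have $\prod\rho_w(\Phi_w)=\prod\epsilon(B_v)=1$. By (a) there is a cuspidal $\tau$ with these signs, and with real components as in Lem.\,\ref{lem:real}. The space $V_5$ is isotropic at every place, hence over $F^+$.

Take a nonzero factorizable $\varphi\in\tau$ whose real components are the vectors $y$. By real approximation, $\varphi$ does not vanish on the finite adelic group. After a translation we may assume $\varphi(1)\ne0$. Then some Fourier coefficient $\varphi_\lambda(1)$ along $[N]$ is nonzero. By Lem.\,\ref{lem:real}(1), $\lambda$ is timelike at every real place, so $k$ is a CM field. Expanding $\varphi_\lambda$ on the compact group $[k^\times/F^{+\times}]$, we find a character $\chi$ for which the $(\lambda,\chi)$-Bessel period of $\varphi$ is nonzero. By Lem.\,\ref{lem:real}(2), $\chi_w=\chi_{m_w}$ with $|m_w|\ge j_v+2$ at every real $w$.

Put $K=F\otimes_{F^+}k$ and $\mu=\chi\circ N_{K/k}$. This character has the required infinity type. The Langlands constant of $F_v/F_w^+$ is a fourth root of unity. Hence inductivity of root numbers and (b) give
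$$
\epsilon(B_v)=\rho_w(\Phi_v)=\varepsilon(\pi_v\times\Ind\mu_v)\,\eta_{K,v}(-1)
$$
at every finite $v$. In particular $K_v$ is a field for $v\in\Sigma$, so $K$ is a field. By (c),
$$L(\tfrac12,\pi\times\Ind\mu)=L(\tfrac12,\Pi\times\Ind\chi)\ne0 .$$
Now (d) shows that $(K,\mu)$ is adapted. \hfill$\Box$

\section{\bf The archimedean integral}\label{sec:arch}

Fix an archimedean place of $F$. In this section write $M=M_j$, $\sigma_s=\sigma_{j,s}$ and $\sigma=\sigma_0$. Let $\h$ be the Lie algebra of $\SL_2(\C)^2$. ``Invariant'' means invariant under $\h$ and $\SU(2)^2$.

\subsection{Uniqueness}
Let $\mathcal F$ be the space of functions $P(x,\bar x)e^{-|x|^2}$ on $V$, with $P$ a polynomial. On functions on $V$, let $t\in\C^\times$ act by $f(x)\mapsto\chi(t)|t|^{-4}f(t^{-1}x)$. The unit circle and the Lie algebra of $\C^\times$ preserve $\mathcal F$. Let $\mathcal F_\chi$ be their space of coinvariants.

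\begin{lemma}\label{lem:tate}
The integral $f\mapsto\int_{\C^\times}f(tx)\chi(t)^{-1}|t|^4\,d^\times t$ induces an isomorphism $\mathcal F_\chi\simeq I(\chi)$.
\end{lemma}

\begin{proof}
Choose a basis of bihomogeneous harmonic polynomials $P$, and decompose $\mathcal F$ into the spaces $\C[|x|^2]Pe^{-|x|^2}$. The circle selects those $P$ whose restrictions to the unit sphere occur in $I(\chi)$. The infinitesimal dilation raises the degree in $|x|^2$ by exactly one, so its cokernel on each space is spanned by $Pe^{-|x|^2}$. On the unit sphere, the integral of this function is a nonzero multiple of $P$.
\end{proof}

Suppose $\chi(-1)=1$. For $f\in I(\chi)$, $u\in\sigma_s^\vee$ and $u'\in\sigma_s$, consider the Godement--Jacquet integral
$$
Z_s(f,u,u')=\int_{\SL_2(\C)}f(g)\,\langle u,\sigma_s(g)u'\rangle\,dg .
$$
With $d=d(o,go)$ we have $|g|^2=2\cosh d$, so $f(g)\ll e^{-2d}$. The matrix coefficient is $\ll(1+d)e^{-d}$, and the volume grows like $e^{2d}$. Thus $Z_s$ converges, and it is continuous in $s$ in the compact picture. It is invariant. It is nonzero because the smooth completion of $I(\chi)$ contains all even test functions on $\SL_2(\C)$.

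\begin{lemma}\label{lem:unique}
An invariant form on $I(\chi)\otimes\sigma^\vee\otimes\sigma$ is zero if $\chi(-1)=-1$, and is a multiple of $Z_0$ if $\chi(-1)=1$.
\end{lemma}

\begin{proof}
The first assertion follows from the action of $(-1,1)$. If $\chi(-1)=1$, extend $\sigma^\vee$ and $\sigma$ to $\GL_2(\C)$ by central characters chosen so that the form is invariant under $\GL_2(\C)^2$. By Lem.\,\ref{lem:tate}, $I(\chi)$ is a quotient of $\mathcal F$. Up to a twist, $\mathcal F$ is the oscillator module for the dual pair $(\GL_2(\C),\GL_2(\C))$. By Howe's theorem \cite{Ho}, the space of maps from this module to an irreducible representation of the pair has dimension at most one.
\end{proof}

\subsection{The effect on cohomology}
Let $\eta$ be a relative Lie algebra $3$-cocycle for $\h$ with values in $I(\chi)\otimes(M\boxtimes M)$. For $\alpha\in C^q(\sigma_s^\vee)$ and $\beta\in C^{3-q}(\sigma_s)$, contract the coefficients and put
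$$
b_s(\alpha,\beta)=Z_s(\eta\wedge\alpha\wedge\beta)\ \in\ \wedge^6(\mathfrak p\oplus\mathfrak p)^*=\C .
$$
Here $\alpha$ is placed on the first factor and $\beta$ on the second.

\begin{prop}\label{prop:scalar}
There is a single constant $c(\eta)$ such that $b_0(\alpha,\beta)=c(\eta)\,(\alpha,\beta)$ for both $q=1$ and $q=2$.
\end{prop}

\begin{proof}
By Lem.\,\ref{lem:complex}, $b_s=c_q(s)\,(\ ,\ )$ on $C^q\times C^{3-q}$, with $c_q$ continuous in $s$. Take $\alpha$ and $\beta$ nonzero and both of degree one. The differential of the relative complex with trivial coefficients is zero. Applying the Leibniz rule to $Z_s(\eta\wedge\alpha\wedge\beta)$ and to the contraction of $\alpha\wedge\beta$ gives
$$
b_s(d\alpha,\beta)=b_s(\alpha,d\beta),\qquad (d\alpha,\beta)=(\alpha,d\beta).
$$
For $s\ne0$ we have $d\alpha\ne0$, so $c_1(s)=c_2(s)$. Now let $s\to0$.
\end{proof}

\subsection{An explicit cocycle}
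We use the Cauchy--Fantappi\`e form, which also underlies the Eisenstein classes of \cite{Ha82,BCG}. The integration along fibres below is modelled on the Thom lemma of Kudla and Millson \cite{KM}.

\begin{prop}\label{prop:cocycle}
Let $\chi(t)=(\bar t/t)^{2m}$ with an integer $|m|\ge j+2$. There are a finite-dimensional representation $\cL$ of $\SL(V)$, a $3$-cocycle $\eta$ for $\SL(V)$ with values in $I(\chi)\otimes\cL$, and an $\SL_2(\C)^2$-map $p:\cL\to M\boxtimes M$, such that $c(p\eta)\ne0$.
\end{prop}

\begin{proof}
By complex conjugation we may assume $m>0$. Put $a=2m-2\ge2j+2$ and $\cL=\Sym^aV^*\otimes\overline{\Sym^aV}$.

\smallskip\noindent\emph{The cocycle.}
The symmetric space of $\SL(V)$ consists of the hermitian metrics $h$ on $V$ of determinant one. For $x\ne0$ let $\xi=h(\cdot,x)\in V^*$, viewed as a function of $h$. Put
$$
\eta(x)=\xi^a\otimes\bar x^a\ \frac{\Omega(\xi)}{\xi(x)^{a+4}},\qquad
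\Omega(\xi)=\sum_{i=1}^4(-1)^{i-1}\xi_i\,d\xi_1\cdots\widehat{d\xi_i}\cdots d\xi_4 .
$$
This form is $\SL(V)$-equivariant. It is closed, since it is pulled back from a holomorphic form of top degree on an open subset of $\mathbb P(V^*)$. Also $\eta(tx)=t^{-a-4}\bar t^{\,a}\eta(x)=\chi(t)|t|^{-4}\eta(x)$. So $\eta$ is a cocycle with values in $I(\chi)\otimes\cL$.

Identify $V^*$ with $M_2(\C)$ by the trace form, and let $\xi^\iota$ be the adjugate of $\xi$. Identify $M\boxtimes M$ with ${\rm End}(M)$. Define
$$
p(\xi^a\otimes\bar x^a)=\big(\det\xi\cdot\overline{\det x}\big)^{(a-j)/2}\ \Sym^j(\xi^\iota)\otimes\overline{\Sym^j(x)} .
$$
Let $\kappa$ be the restriction of $p\eta(1)$ to $X\times X$. It is a closed ${\rm End}(M)$-valued $3$-form, equivariant under the diagonal $\SL_2(\C)$.

\smallskip\noindent\emph{Decay.}
Measure $M$ at each point of $X$ by the equivariant metric. At the base point $\xi=x^*$. So there $p\eta(x)$ is $\overline{\det x}^{\,a-j}$ times a smooth function on $V\smallsetminus0$ that is positively homogeneous of degree $-4-2(a-j)$. Since $\h$ preserves the determinant, the derivatives of $p\eta$ along $\h$ have the same form. By equivariance, $\kappa$ and its first derivatives at $(z,z')$ are
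\begin{equation}\label{eqn:decay}
\ll e^{-(a-j+2)d}\le e^{-(j+4)d},\qquad d=d(z,z').
\end{equation}
Parallel transport over a distance $d$ changes norms on $M$ by a factor of at most $e^{jd}$.

\smallskip\noindent\emph{The fibre integral.}
For a form $\beta$ on $X$ with values in $\sigma\otimes M$, put
$$\mathsf T\beta(z)=\int_{z'\in X}\kappa(z,z')\wedge\beta(z').$$
By \eqref{eqn:decay} and Stokes's theorem, $\mathsf T$ is defined and commutes with $d$ up to sign whenever $\beta$ and $d\beta$ grow at most like $(1+d)e^{jd}$. View cochains as equivariant forms on $X$. Writing $z'=go$ in the integral $Z_0$ shows that $b_0(\alpha,\beta)$ is a fixed nonzero multiple of $(\alpha,\mathsf T\beta)$ for $\alpha\in C^2$ and $\beta\in C^1$. It therefore suffices to show that $\mathsf T\beta\ne0$ for $0\ne\beta\in C^1(\sigma)$.

On the fibre $z=o$, the matrix $\xi$ runs over the positive hermitian matrices of determinant one. There $\Omega(\xi)$ is a nonzero constant multiple of the hyperbolic volume form. Hence $\int_{z'}\kappa(o,z')$ is a nonzero multiple of the operator
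$$
\int_X\frac{\Sym^j(\xi^{-1})\otimes1}{({\rm tr}\,\xi)^{a+4}}\ d{\rm vol}(\xi).
$$
This operator is positive definite, and it is scalar by Schur's lemma for $\SU(2)$. By equivariance, $\int_{z'}\kappa(z,z')$ is the same nonzero scalar $c$ for every $z$.

The form $\beta$ is closed and bounded. Choose a primitive $\beta=d\gamma$; then $\gamma$ grows at most like $(1+d)e^{jd}$. We have
$$
\mathsf T\gamma(z)-c\,\gamma(z)=\int_{z'}\kappa(z,z')\int_z^{z'}\beta .
$$
The right side is an equivariant function of $z$. Its value at $o$ is an $\SU(2)$-fixed vector of $\sigma\otimes M$, so it is zero by Lem.\,\ref{lem:complex}. Thus $\mathsf T\gamma=c\gamma$. Differentiating gives $\mathsf T\beta=\pm c\beta\ne0$.
\end{proof}

\section{\bf The main theorem on rational structures}

\subsection{All correspondences are $\Lambda$-linear}
Let $F$ be any totally imaginary field. Take a class $c=[\Theta\circ\bigotimes\eta_v]$ as in Prop.\,\ref{prop:low} and a pure tensor $p=\bigotimes p_v$. For $\varphi\in\N_B$ and $\varphi'\in\N$, the integral
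\begin{equation}\label{eqn:tri}
(f,u,u')\longmapsto\int_{\Gamma_S\backslash S(F_\infty)}\Theta(f)(g,g')\,\varphi(u)(g)\,\varphi'(u')(g')\,dg\,dg'
\end{equation}
converges, by the rapid decay of cusp forms. It is an invariant form on $(\bigotimes I_v)\otimes\pi_\infty\otimes\pi_\infty$. Apply Lem.\,\ref{lem:unique} at one place at a time. The form vanishes if some $\chi_v$ is odd. Otherwise it equals $\ell(\varphi,\varphi')\bigotimes_vZ_0$ for a bilinear form $\ell$. Then \eqref{eqn:T} and Prop.\,\ref{prop:scalar} give
\begin{equation}\label{eqn:key}
\big(T_{c,p}(\alpha\otimes\varphi),\ \beta\otimes\varphi'\big)=C\prod_vc(p_v\eta_v)\cdot\ell(\varphi,\varphi')\,(\alpha,\beta)
\end{equation}
for all $\alpha,\beta\in A$. The constant $C\ne0$ accounts for measures and orientations. It does not depend on the degrees, because grouping the local factors of $\alpha\wedge\beta$ by places produces the same sign on both sides.

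\begin{thm}\label{thm:linear}
Every map $T_{c,p}$ is $\Lambda$-linear.
\end{thm}

\begin{proof}
By linearity we may assume that $\cL$ is irreducible, that $p$ is a pure tensor, and that $c$ is one of the classes in Prop.\,\ref{prop:low}. If $c$ is an invariant form, then $T_{c,p}=0$, since the forms $\varphi'(u')$ have integral zero. Otherwise \eqref{eqn:key} shows that $T_{c,p}$ has the form $1_A\otimes u$.
\end{proof}

\subsection{A theta class}

\begin{thm}\label{thm:theta}
Let $F$ be totally imaginary, and let $(K,\mu)$ be adapted to $\pi^B$. For suitable levels, some $T_{c,p}$ has a nonzero component $H_B(\pi)\to H(\pi)$.
\end{thm}

\begin{proof}
Consider the Weil representation attached to $W$ on the Schwartz space of $B\otimes\A$, with theta functions $\theta_\Phi$. The metaplectic extension splits over $\G(\A)$, compatibly with rational points \cite[\S3.1]{GR}. On $S(\A)$ this splitting agrees with the usual one for the dual pair $({\rm O}(B),\SL_2)$. Indeed, the two differ by an automorphic character of $S(\A)$, which is trivial by strong approximation. The norm-one torus $K^1\subset B^1$ acts by left multiplication and commutes with $\G$. Put
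$$
\Theta_\Phi(g)=\int_{[K^1]}\theta_\Phi(gt)\mu(t)\,dt,\qquad g\in\G(\A).
$$

At an archimedean place, use the model attached to the polarization $W_v=V\oplus V^*$. There $\SL(V)$ acts linearly on functions on $V$, and $t\in K_v^1=\C^\times$ acts by $f(x)\mapsto|t|^{-4}f(t^{-1}x)$. The restriction of $\mu_v$ to $K_v^1$ is $\chi_v(t)=(t/\bar t)^{\pm2m_v}$. Fix the finite part $\Phi_f$ and let $\Phi_\infty$ range over $\bigotimes_v\mathcal F$. By Lem.\,\ref{lem:tate}, $\Phi\mapsto\Theta_\Phi$ factors through a map $\Theta$ from $\bigotimes I(\chi_v)$ to automorphic forms. Take $\eta_v$ and $p_v$ from Prop.\,\ref{prop:cocycle}, and put $c=[\Theta\circ\bigotimes\eta_v]$ and $p=\bigotimes p_v$. By \eqref{eqn:key}, it remains to make $\ell$ nonzero on $\pi^B_f\otimes\pi_f$.

We use Shimizu's theorem (\cite{Sz}; see also \cite{Wa}). As $\Phi$ and $\varphi'\in\pi$ vary, the functions
$$
(h_1,h_2)\longmapsto\int_{[\SL_2]}\theta_\Phi(g';h_1,h_2)\,\varphi'(g')\,dg'
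$$
on $B^1(\A)^2$ span the same space as the products $\varphi_1(h_1)\varphi_2(h_2)$ with $\varphi_i\in\pi^B$. The $\mu$-period over $[K^\times/F^\times]$ is nonzero on $\pi^B$. By Fubini's theorem, some $\varphi_1\in\pi^B$ has a nonzero $\mu$-period over $[K^1]$. Choose $\varphi_2$ nonzero on $B^1(\A)$, and put $\varphi=\bar\varphi_2\in\pi^B$. Integrating against $\mu(h_1)\varphi(h_2)$ over $[K^1]\times[B^1]$, we find $\Phi$ and $\varphi'$ with
$$
\int_{[S]}\Theta_\Phi(g,g')\,\varphi(g)\,\varphi'(g')\,dg\,dg'\ne0 .
$$
By linearity and continuity, we may take all three vectors factorizable and $\Phi_\infty\in\bigotimes\mathcal F$. By strong approximation, this integral is a positive multiple of \eqref{eqn:tri} for $\Gamma_S$ small enough. Hence $\ell\ne0$.
\end{proof}

\subsection{Statement and proof of the main theorem}
In parts (i) and (ii) the levels are arbitrary, subject to $H_B(\pi)$ and $H(\pi)$ being nonzero. For trivial coefficients, let ${\rm Reg}_q^2\in\R^\times/\Q^{\times2}$ denote the Gram determinant of a $\Q$-basis in degree $q$, for the $L^2$ inner product on harmonic forms.

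\begin{thm}\label{thm:main}
Let $F$ be a CM field. In (i) and (ii), let $\pi$ be a cuspidal representation of $\PGL_2(\A)$ that is cohomological for $M$, transfers to $G_B$, and has no exceptional place.
\begin{enumerate}
\item[(i)] Every $\Lambda$-linear map $H_B(\pi)\to H(\pi)$, extended by zero, is a complex linear combination of $E$-rational $\Lambda$-linear maps $H_B\to H$.
\item[(ii)] If $E$ contains the Hecke eigenvalues of $\pi$, then $\nu\in\Lambda$ preserves the $E$-structure of $H_B(\pi)$ if and only if it preserves that of $H(\pi)$.
\item[(iii)] Let $M$ be trivial and $E=\Q$. Suppose that $U$ and $U_B$ agree away from $\Sigma$. For $v\in\Sigma$, suppose that $U_v$ is an Iwahori subgroup and that $U_{B,v}$ is the image of $\mathcal O_{B_v}^\times$. Then there is a $\Lambda$-linear isomorphism $J$ over $\Q$ from $H_B$ onto the $\Sigma$-new part $H^{\rm new}$ of $H$, commuting with the Hecke operators away from $\Sigma$. Moreover, there is one number $\delta\in\Q_{>0}$ such that
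$$
{\rm Reg}^2_{r+i}(H^{\rm new})=\delta^{\binom ri}\,{\rm Reg}^2_{r+i}(H_B),\qquad 0\le i\le r.
$$
\end{enumerate}
Parts (i) and (ii) also hold over any totally imaginary field, with no local condition, whenever $\pi^B$ has an adapted pair.
\end{thm}

\begin{proof}
(i) An adapted pair exists by Prop.\,\ref{prop:nv}, or by assumption. By Thm.\,\ref{thm:theta}, some $T_{c,p}$ has a nonzero component $H_B(\pi)\to H(\pi)$. By Sect.\,\ref{sec:corr}, the same holds for some $T_{c,p}$ defined over $E$. This map is $\Lambda$-linear by Thm.\,\ref{thm:linear}. Now apply Lem.\,\ref{lem:hecke}.

(ii) By strong multiplicity one, the projections onto the $\pi$-summands are defined over $E$. So by (i), the $E$-structure of $H(\pi)$ is spanned by images of the $E$-structure of $H_B(\pi)$ under maps commuting with $\nu$. Taking transposes gives the same statement with the two spaces exchanged. This proves both implications.

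(iii) For each $\pi^B$ in $H_B$ and each $v\in\Sigma$, the representation $\pi_v^B$ is an unramified character. So $\pi_v$ is an unramified twist of the Steinberg representation, and no place is exceptional. The Iwahori-fixed space of $\pi_v$ is a line. Hence $\N_B$ is isomorphic to the $\Sigma$-new part of $\N$, as a module for the Hecke algebra away from $\Sigma$.

Consider the $\Q$-vector space of rational $\Lambda$-linear maps $H_B\to H$ that commute with this Hecke algebra. The commutation conditions are linear and rational. So by (i), the complexification of this space contains an injective map. Injectivity is a Zariski-open condition, so the space itself contains an injective map $J$. By strong multiplicity one and a count of dimensions, its image is $H^{\rm new}$.

Let $J^t$ be the transpose of $J$ for the Poincar\'e pairings. Then $J^tJ=1_A\otimes u$ is rational. Since $J$ commutes with the Hodge star, for real classes $x$ and $y$ we have
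$$
\langle Jx,Jy\rangle=(Jx,J{*y})=(J^tJx,*y)=\langle J^tJx,y\rangle .
$$
So the quotient of the Gram determinants in degree $r+i$ is the determinant of $J^tJ$ in that degree, namely $(\det u)^{\binom ri}$. The case $i=0$ shows that $\delta=\det u$ is rational and positive.
\end{proof}

\subsection{Compatibility with the conjecture of Prasanna and Venkatesh}\label{sec:PV}
Let $M$ be trivial, and let $\pi$ have rational Hecke eigenvalues. In the notation of \cite{PV}, $\Lambda=\wedge^\bullet\mathfrak a_G^*$. The Beilinson regulator is expected to give a rational structure $L^*\subset\mathfrak a_G^*$, where $L$ is a motivic cohomology group of the adjoint motive of $\pi$. The conjecture \cite[Conj.\,1.2.1]{PV} asserts that $L^*$ preserves the rational cohomology attached to $\pi$.

The space $L^*$ is the same for $\pi$ and $\pi^B$. Therefore, under the hypotheses of Thm.\,\ref{thm:main}(ii), \emph{the conjecture holds for $\pi^B$ if and only if it holds for $\pi$.} Part (iii) gives their prediction on inner forms for the spaces considered there, and extends it from the lowest degree to all degrees.

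\subsection{An example}
Let $F$ be a quartic CM field. Let $\pi$ be a newform for trivial coefficients with rational eigenvalues, whose conductor is exactly divisible by each prime of $\Sigma$. At the new levels, $H(\pi)$ and $H_B(\pi)$ have dimensions $1,2,1$ in degrees $2,3,4$. Fix a basis of $A$, and normalize the two newforms to have Petersson square one.

Integrating the resulting harmonic forms over rational cycles in $Y$ gives a number $P^2$, a $2\times2$ matrix $P^3$, and a number $P^4$. Define $P_B^2$, $P_B^3$ and $P_B^4$ in the same way. By Thm.\,\ref{thm:main}, rational bases of cycles can be chosen so that
$$
P_B^2=c\,P^2,\qquad P_B^3=c\,P^3,\qquad P_B^4=c\,P^4,
$$
for one constant $c$ with $c^2\in\Q^\times$. Torus periods and Poincar\'e duality control $P^2$, $P^4$ and $\det P^3$. The equality of the full matrices in degree three is the new information.

\end{document}
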